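\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}

\title{Measure rigidity for triangular $\Z^2$-subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{subshift, cellular automaton, measure rigidity, joining, Latin square}

\begin{document}

\begin{abstract}
A Latin square defines a $\Z^2$-subshift in which any two vertices of a unit triangle determine the third. Such systems are known to be rigid when the square comes from a suitable group. We prove rigidity theorems that assume no algebraic structure. For almost every Latin square, the uniform measure is the only invariant measure that has positive entropy and is ergodic for the horizontal shift. This measure has minimal self-joinings of all orders, and so it is mixing of all orders. For every Latin square, measurable isomorphisms are continuous, and the associated cellular automaton randomizes every fully supported Markov measure.
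\end{abstract}
\maketitle

\section{Introduction}

A \emph{$\Z^2$-subshift} is a closed, translation invariant set of colorings of $\Z^2$ by a finite alphabet. Franks and Kra~\cite{FK} call it \emph{polygonal} if, for some convex polygon, the color of each vertex is determined by the remaining colors in the polygon. The model is Ledrappier's system~\cite{Led}, given by
\[
x(m,n)+x(m+1,n)+x(m,n+1)=0 \pmod 2.
\]
They show that much of the geometry of this example persists when the linear rule is dropped. Our goal is to understand what happens to its ergodic theory.

We keep the triangle and allow any rule. Let $Q$ be an alphabet with $q\ge2$ symbols. A \emph{Latin square} of order $q$ is a set $L\subset Q^3$ such that any values of two of the coordinates extend to exactly one element of $L$. Its \emph{Latin shift} is
\[
X_L=\{x\in Q^{\Z^2}\colon (x(m,n),x(m+1,n),x(m,n+1))\in L\text{ for all }m,n\}.
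\]
Every subshift coded by this triangle lies in a Latin shift, because a partial Latin square embeds in a finite Latin square~\cite{Ev}. Each horizontal row of $x\in X_L$ is the image of the row below under a cellular automaton $F_L\colon Q^\Z\to Q^\Z$. Invariant measures on $X_L$ correspond to measures on $Q^\Z$ that are invariant under both $F_L$ and the shift. (All measures are probability measures.) We write $h(\mu)$ for the entropy of the horizontal shift. The \emph{uniform measure} $\lambda$ makes the symbols in each row independent and uniform. It is the only invariant measure of entropy $\log q$.

Describing the other invariant measures is a symbolic form of Furstenberg's $\times2,\times3$ problem~\cite{Fu}, which Rudolph~\cite{Ru} solved in positive entropy. For affine rules over $\Z/p\Z$, Host, Maass and Mart\'inez~\cite{HMM} showed that $\lambda$ is the only invariant measure of positive entropy that is ergodic for the horizontal shift. Pivato~\cite{Pi} and Sablik~\cite{Sa} treated other rules built from groups. Ergodicity for the whole $\Z^2$-action is not enough: Einsiedler~\cite{Ei} realized every entropy between $0$ and $\log2$ inside Ledrappier's system. Franks and Kra~\cite[Section 7]{FK} ask whether nonalgebraic polygonal shifts are similarly rich in subsystems.

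These rigidity theorems are proved by showing that a measure is invariant under translations in a group. A typical Latin square offers no group, but we show that it is rigid nonetheless. In Definition~\ref{def:generic} we call a Latin square \emph{generic} if it satisfies four finite combinatorial conditions. By Theorem~\ref{thm:random}, the proportion of Latin squares of order $q$ that are generic tends to $1$ as $q\to\infty$.

\begin{thm}\label{thm:measures}
Let $L$ be generic and let $\mu$ be an invariant measure on $X_L$. Then $\mu=\lambda$ in each of the following cases:
\begin{enumerate}
\item $\mu$ is ergodic for the horizontal shift and $h(\mu)>0$;
\item $\mu$ is ergodic for $\Z^2$ and $h(\mu)>\frac45\log q$.
\end{enumerate}
\end{thm}

In particular the entropies of subsystems omit an interval (Corollary~\ref{cor:subshifts}), in contrast with Einsiedler's theorem.

For joinings we obtain a complete classification, with no hypothesis on entropy or on individual directions. Call two random colorings $x\in X_L$ and $x'\in X_{L'}$ \emph{copies} of each other if almost surely $x'(u+v)=g(x(u))$ for all $u$. Here $v\in\Z^2$ is fixed, and $g$ is a fixed bijection of the alphabets that carries $L$ to $L'$.

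\begin{thm}\label{thm:joinings}
Let $L_1,\dots,L_r$ be generic. In any ergodic joining of the $\Z^2$-systems $(X_{L_s},\lambda)$, the coordinates fall into mutually independent classes, and the coordinates in each class are copies of each other.
\end{thm}

Thus a generic $(X_L,\lambda)$ has minimal self-joinings of all orders. It has no nontrivial factors and is mixing of all orders (Corollary~\ref{cor:mixing}). Ledrappier introduced his system because it is mixing but not $3$-fold mixing, and that behavior is therefore exceptional among Latin shifts. The closest analog that we know is the classification of joinings on homogeneous spaces by Einsiedler and Lindenstrauss~\cite{EL}.

Two further results hold without genericity. A cellular automaton is \emph{bipermutive} if its local rule involves at least two coordinates and is a bijection in the leftmost one and in the rightmost one. It \emph{randomizes} a measure $\mu$ if its iterates carry $\mu$ weakly to the uniform Bernoulli measure along a set of times of density one. Randomization was discovered by Miyamoto~\cite{Mi} and Lind~\cite{Li} for addition modulo $2$, and it is well understood for abelian rules~\cite{PY,HST}. For nonlinear bipermutive rules it has been observed in simulations (see~\cite{KT}), but we know of no earlier proof. Write $\mu[w]$ for the measure of the cylinder of a word $w$.

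\begin{thm}\label{thm:randomize}
Let $\mu$ be a shift invariant measure on $Q^\Z$ and let $\varepsilon>0$.
\begin{enumerate}
\item If $\mu[ws]\ge\varepsilon\mu[w]$ for all words $w$ and symbols $s$, then every bipermutive cellular automaton randomizes $\mu$.
\item If $\mu[ws]\le(1-\varepsilon)\mu[w]$ for all $w$ and $s$, then $F_L$ randomizes $\mu$ for every generic $L$.
\end{enumerate}
\end{thm}

The first part covers all fully supported Markov measures, and the second covers all Bernoulli measures other than point masses. Our last result is a nonalgebraic counterpart of the isomorphism rigidity of Kitchens and Schmidt~\cite{KS}.

\begin{thm}\label{thm:continuous}
For any Latin squares $L$ and $L'$, every measurable $\Z^2$-equivariant map from $(X_L,\lambda)$ to $X_{L'}$ agrees almost everywhere with a sliding block code.
\end{thm}

The proofs use the three families of half planes bounded by lines parallel to the sides of the triangle. Conditional expectations on these half planes commute (Section~\ref{sec:background}). Conditioning on the information common to three half planes \emph{with empty intersection} produces a finite geometry that maps into $L$. This geometry is built from subsquares, and if they are small, then it contains more triples than symbols. A generic square has no room for such an object (Section~\ref{sec:generic}).

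We do not classify measures of zero entropy, nor measures of small entropy that are ergodic only for the whole action. Also, the orders $q$ for which we obtain generic squares are extremely large. We return to these points in Section~\ref{sec:further}.

\section{Background on half planes and entropy}\label{sec:background}

\subsection{Symmetric coordinates}
For $z\in\Z^3$ put $|z|=z_1+z_2+z_3$. Order $\Z^3$ coordinatewise, write $z\wedge z'$ for the coordinatewise minimum, and put $\one=(1,1,1)$. The map $(m,n)\mapsto(m+n,-m,-n)$ identifies $\Z^2$ with the set of \emph{sites} $\{u\colon|u|=0\}$. A \emph{triangle} is a vector $d$ with $|d|=1$. Its sites are the vectors $d-e_i$, and $X_L$ is defined by the conditions
\[
\tau_d:=(x(d-e_1),x(d-e_2),x(d-e_3))\in L.
\]

The \emph{row} of type $i$ and level $a$ is $\{u\colon u_i=a\}$. We let $T_i$ be a unit translation along the rows of type $i$. The coloring of a row of level $a$ determines that of the parallel row of level $a-1$. Conversely, once row $a-1$ is known, the color of any one site in row $a$ determines all of row $a$.

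For $|z|\ge0$, the set of sites $\Delta(z)=\{u\colon u\le z\}$ has $|z|+1$ sites on each side. Its legal colorings correspond bijectively to the colorings of any one side. Hence under $\lambda$ the rows of all three types consist of independent uniform symbols, and each $T_i$ is ergodic.

\subsection{Entropy}
By a \emph{process} we mean an equivariant random element $x$ of a Latin shift, defined on a standard probability space with a measure preserving $\Z^2$-action. A finite tuple of processes is again a process, for the product of the Latin squares. All $\sigma$-algebras are taken modulo null sets. Let $\cA_i(a)=\cA^x_i(a)$ be generated by the colors in the half plane $\{u_i\le a\}$, or equivalently by its boundary row.

For a $\Z^2$-invariant $\sigma$-algebra $\cG$, let $h(x\mid\cG)$ be the entropy per site of a row, conditioned on $\cG$. It is the same for the three types, because the sides of $\Delta(z)$ determine each other. Since $\cA_i(a)$ increases to $\sigma(x)$, it is also the relative entropy of $T_i$ on $\sigma(x)$. The Abramov--Rokhlin formula therefore gives
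\begin{equation}\label{eq:chain}
h((x,x')\mid\cG)=h(x\mid\cG)+h(x'\mid\sigma(x)\vee\cG).
\end{equation}

The next lemmas adapt familiar tools. Uniformity of conditional measures goes back to Rudolph~\cite{Ru}, and appears for cellular automata in~\cite{HMM,Pi,Tal}. Lemma~\ref{lem:commute} is a form of the product structure of Einsiedler and Katok~\cite{EK}.

\begin{lemma}\label{lem:ray}
For every site $u$,
\[
H(x(u)\mid\cA_i(u_i-1)\vee\cG)=h(x\mid\cG).
\]
For $j\ne i$, the law of $x(u)$ given $\cA_i(u_i-1)$ equals its law given the colors on the ray $\{v\colon v_j=u_j,\ v_i<u_i\}$.
\end{lemma}

\begin{proof}
Let $u^m$ be the site with $u^m_i=u_i$ and $u^m_j=u_j+m$, and let $\cR_m$ be generated by the ray $\{v_j=u_j+m,\ v_i<u_i\}$. Then $\cR_m$ increases to $\cA_i(u_i-1)$. For $m\geq0$, the colors $x(u)$ and $x(u^m)$ determine each other given $\cR_m$. Thus
\[
H(x(u)\mid\cR_m\vee\cG)=H(x(u^m)\mid\cR_m\vee\cG)=h(x\mid\cG).
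\]
Letting $m\to\infty$ gives the first claim. For trivial $\cG$, the entropies given $\cR_0$ and given $\cA_i(u_i-1)$ are equal, and the second claim follows.
\end{proof}

Let $\cI_l$ be the $\sigma$-algebra of $T_l$-invariant sets, and put $\cI=\cI_1\vee\cI_2\vee\cI_3$.

\begin{lemma}\label{lem:invariant}
If $x$ generates the system, then $\cI\subset\cA_i(a)$ for all $i$ and $a$.
\end{lemma}

\begin{proof}
Computing with rows of type $l$, and using that entropy is the average of the entropies of the ergodic components, we get $h(x\mid\cI_l)=h(x)$. By Lemma~\ref{lem:ray}, $\cA_i(b+1)$ is then independent of $\cI_l$ given $\cA_i(b)$, for every $b$. Hence $x$ is independent of $\cI_l$ given $\cA_i(a)$. As $x$ generates, $\cI_l\subset\cA_i(a)$.
\end{proof}

\begin{lemma}\label{lem:commute}
The conditional expectations on $\cA_i(a)$ and $\cA_j(b)$ commute.
\end{lemma}

\begin{proof}
We may assume $i\ne j$. Let $\cR$ be generated by the ray $\{u_j=b,\ u_i\le a\}$, so that $\cR\subset\cA_i(a)\cap\cA_j(b)$. Apply Lemma~\ref{lem:ray} to the remaining sites of the row $\{u_j=b\}$ in order. It shows that the law of this row given $\cA_i(a)$ is $\cR$-measurable. So the product of the two conditional expectations is $\E(\cdot\mid\cR)$, which is self-adjoint.
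\end{proof}

\subsection{Branching numbers}
To treat joinings we allow extra conditioning. Suppose that the system is generated by $x$ and finitely many other processes $x^s$, possibly none. A \emph{frame} for $x$ is a choice of integers $a_{s,i}$. Given a frame, put
\[
\cF_i(a)=\cA_i^x(a)\vee\bigvee_s\cA_i^{x^s}(a_{s,i}),\qquad
\cC(z)=\cF_1(z_1)\cap\cF_2(z_2)\cap\cF_3(z_3).
\]
We stress that $\cC(z)$ is defined for all $z\in\Z^3$, and that it may be large even when $|z|<0$. Lemma~\ref{lem:invariant}, applied to the tuple of all the processes, shows that $\cI\subset\cC(z)$.

\begin{lemma}\label{lem:branch}
In any frame the following hold.
\begin{enumerate}
\item Given $\cF_i(a-1)$, the row of $x$ of type $i$ and level $a$ is uniform on a set of $k_i(a)\le q$ values. The \emph{branching number} $k_i(a)$ is $\cI_i$-measurable.
\item $\cC(z)$ and $\cC(z')$ are independent given $\cC(z\wedge z')$.
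\item Let $|z|\ge0$ and let $u\in\Delta(z)$ have $u_i=z_i$. Then $\cC(z)$ is generated by $\cC(z-e_i)$ and $x(u)$. Given $\cC(z-e_i)$, the color $x(u)$ is uniform on $k_i(z_i)$ values.
\item Let $y\le z$ and $K=\prod_i\prod_{y_i<a\le z_i}k_i(a)$. Given $\cC(y)$, the $\sigma$-algebra $\cC(z)$ consists of atoms of mass at least $1/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The row has at most $q$ values given $\cF_i(a-1)$. The conditional probability of the value that occurs is a $T_i$-invariant function, so it is $\cF_i(a-1)$-measurable. Thus all possible values are equally likely, which is (1).

Two coordinates of a translation can be prescribed freely. So for $i\ne j$ we can translate each process separately to make $\cF_i(a)$ and $\cF_j(b)$ half plane algebras of a single tuple. By Lemma~\ref{lem:commute}, all the operators $\E(\cdot\mid\cF_i(a))$ commute, and $\E(\cdot\mid\cC(z))$ is the product of three of them. This gives (2). It also shows that
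\begin{equation}\label{eq:down}
\E(f\mid\cC(z-e_i))=\E(f\mid\cF_i(z_i-1))
\end{equation}
for bounded $\cC(z)$-measurable $f$.

In (3), the law of $x(u)$ is given by (1) and~\eqref{eq:down}. On the event $B=\{x(u)=s\}$, such an $f$ equals the ratio of the conditional expectations of $f1_B$ and $1_B$ on $\cF_i(z_i-1)$. By~\eqref{eq:down} this ratio is $\cC(z-e_i)$-measurable, which proves (3).

Finally, if $f\ge0$ then~\eqref{eq:down} is at least $f/k_i(z_i)$. Iterating gives $\E(f\mid\cC(y))\ge f/K$, and (4) follows.
\end{proof}

The number $k_i(a)$ depends only on the levels $a_{s,i}$ of type $i$, and it can only increase when these are lowered. When there are no other processes, $\E\log k_i(a)=h(x)$ by Lemma~\ref{lem:ray}.

\begin{lemma}\label{lem:remote}
Suppose that $x$ has law $\lambda$. Split the other processes into two tuples $x'$ and $x''$, where $x''$ is independent of $x$ and may be empty. Fix $a$ and the levels of $x''$. Then almost surely $k_i(a)=q$ once the levels of $x'$ are low enough.
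\end{lemma}

\begin{proof}
Write $\cA$ and $\cA'$ for the algebras of type $i$ of $x$ and $x'$, and let $\cG=\sigma(x'')$. Put
\begin{align*}
\alpha_m&=H(\cA(1)\mid\cA(0)\vee\cA'(-m)\vee\cG),\\
\beta_m&=H(\cA'(1)\mid\cA'(0)\vee\cA(m+1)\vee\cG).
\end{align*}
Compute $H(\cA(n)\vee\cA'(n)\mid\cA(0)\vee\cA'(0)\vee\cG)$ in two ways. Lemma~\ref{lem:ray} and the chain rule give
\[
n\,h((x,x')\mid\cG)=\sum_{m=0}^{n-1}(\alpha_m+\beta_m).
\]
The sequence $\alpha_m$ is nondecreasing, and $\beta_m\to h(x'\mid\sigma(x)\vee\cG)$. By~\eqref{eq:chain}, $\alpha_m\to h(x\mid\cG)=\log q$. Hence $\E\log k_i(a)\to\log q$ as the levels of $x'$ decrease. The integers $k_i(a)\le q$ are monotone in these levels, and the claim follows.
\end{proof}

\section{Arbitrary Latin squares}\label{sec:all}

\subsection{Randomization}
As in the work of Johnson and Rudolph on the circle~\cite{JR}, we pass a property of $\mu$ to a jointly invariant limit.

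\begin{proof}[Proof of Theorem~\ref{thm:randomize}(1)]
Compose the automaton with a power of the shift so that its neighborhood is $[0,m]$, and group the symbols into blocks of length $m$. The automaton becomes some $F=F_L$, and the hypothesis holds with $\varepsilon^m$, which we rename $\varepsilon$.

The preimages of a word $ws$ are obtained by extending each preimage of $w$ by one uniquely determined symbol. So the hypothesis passes from $\mu$ to $F\mu$. It also passes to averages and weak limits. Let $\nu$ be a limit point of $\frac1N\sum_{n<N}F^n\mu$, viewed as an invariant measure on $X_L$. Given the symbols to its left, a symbol has law of full support. By Lemmas~\ref{lem:ray} and~\ref{lem:branch}(1), this law is uniform on $k_1$ values. Hence $k_1=q$ and $\nu=\lambda$.

So the averages converge to the uniform Bernoulli measure. That measure is an extreme point of the compact convex set of shift invariant measures. Therefore the sequence $F^n\mu$ spends a proportion of time tending to $1$ in each of its neighborhoods.
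\end{proof}

\subsection{Continuity of equivariant maps}

\begin{proof}[Proof of Theorem~\ref{thm:continuous}]
Let $x$ have law $\lambda$ and let $x'$ be its image. Each $T_i$ is ergodic, so all branching numbers are constant. By Lemma~\ref{lem:remote} and invariance, there is $N\geq 0$ such that for all $i$ and all $a>N$, row $a$ of $x$ is uniform on $q$ values given $\cA^x_i(a-1)\vee\cA_i^{x'}(0)$. Thus $x$ is independent of $\cA_i^{x'}(0)$ given $\cA_i^x(N)$. As $x'$ is a function of $x$, the color $x'(0)$ is measurable for each of the three algebras $\cA_i^x(N)$.

By the proof of Lemma~\ref{lem:commute}, $\cA^x_1(N)\cap\cA^x_2(N)$ and $\cA^x_1(N)\cap\cA^x_3(N)$ are generated by two opposite rays in the row $\{u_1=N\}$. The symbols in this row are independent, so $x'(0)$ is a function of the finitely many symbols common to the two rays.
\end{proof}

\section{Triangles in generic squares}\label{sec:generic}

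\subsection{Defining the class of squares}
A \emph{subsquare} of order $t$ is a product $A_1\times A_2\times A_3$ of $t$-element sets that contains $t^2$ triples of $L$. A \emph{rectangle} of type $i$ consists of the four triples obtained by allowing two values in each coordinate other than $i$. Their $i$th coordinates are its \emph{entries}. An \emph{isotopy} from $L$ to $L'$ is a triple of bijections $(g_1,g_2,g_3)$ whose product maps $L$ onto $L'$.

\begin{defn}\label{def:generic}
Let $e_0=2^{1200}$. A Latin square of order $q>2^{40}$ is \emph{generic} if:
\begin{enumerate}
\item[(G1)] any $e\le e_0$ triples of $L$ involve at least $e$ elements of $Q$;
\item[(G2)] every subsquare has order $q$ or order at most $3$;
\item[(G3)] for each $i$ and each set $Y$ of four symbols, fewer than $q/2$ rectangles of type $i$ have all their entries in $Y$;
\item[(G4)] the identity is the only isotopy from $L$ to itself.
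\end{enumerate}
\end{defn}

These conditions are symmetric in the three types. In this section and the next, all Latin squares are generic. Our use of (G1) is in the spirit of Hrushovski's use of sparseness to exclude group configurations~\cite{Hr}.

\begin{lemma}\label{lem:hall}
Let $D$ be a finite set of triangles. Let $\nu$ be a measure on $X_L$ under which the $\tau_d$, $d\in D$, take at most $e_0$ values altogether. Suppose that the numbers $m_i(d)$ satisfy
\begin{equation}\label{eq:spread}
m_i(d)\,\nu(\tau_d=\tau)\le\nu(x(d-e_i)=\tau_i)\qquad(\tau\in L).
\end{equation}
Then there are $\theta_i(d)\ge0$ with $\sum_i\theta_i(d)=1$ for each $d\in D$, such that at each site $u$,
\begin{equation}\label{eq:capacity}
\sum_{i\colon u+e_i\in D}m_i(u+e_i)\,\theta_i(u+e_i)\le1.
\end{equation}
\end{lemma}

\begin{proof}
By (G1) and Hall's marriage theorem, we can choose a coordinate $r(\tau)$ for each triple $\tau$ that occurs, so that the symbols $\tau_{r(\tau)}$ are distinct. Put $\theta_i(d)=\nu(r(\tau_d)=i)$. By~\eqref{eq:spread}, the left side of~\eqref{eq:capacity} is at most $\sum_\tau\nu(x(u)=\tau_{r(\tau)})\le1$.
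\end{proof}

By Lemma~\ref{lem:branch}(3), given $\cC(d-e_i)$ the color $x(d-e_i)$ is known and $\tau_d$ is uniform on $k_i(d_i)$ triples. So if $y\le d-\one$ for all $d\in D$, almost every conditional measure given $\cC(y)$ satisfies~\eqref{eq:spread} with $m_i(d)=k_i(d_i)$. The branching numbers are constant under such a measure, since $\cI\subset\cC(y)$.

\subsection{The geometry of one triangle}
Fix a process $x$ in $X_L$ and a frame. Call the triangle $d$ \emph{full} if $k_i(d_i)=q$ for all three $i$. This is an event in $\cI$.

\begin{prop}\label{prop:triangle}
Let $d$ be a triangle and $y=d-\one$.
\begin{enumerate}
\item Almost surely, if all three numbers $k_i(d_i)$ are at least $2$ and $d$ is not full, then none of them equals $q$ and at most one exceeds $4$.
\item On the event that $d$ is full, $\cC(y+e_i)=\cC(y)$ for each $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Work under a conditional measure given $\cC(y)$ for which all $k_i:=k_i(d_i)$ are at least $2$. By Lemma~\ref{lem:branch}(4), the atoms of $\cC(d)$ form a finite set $\Omega$. Each point of $\Omega$ carries a triple $\tau_d$. Call the atoms of $\cC(d-e_i)$ \emph{$i$-lines}, and the atoms of $\cC(y+e_i)$ \emph{$i$-planes}.

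Let $\{i,j,l\}=\{1,2,3\}$. By Lemma~\ref{lem:branch}(3), an $i$-line has $k_i$ points of equal mass. On it, the $i$th coordinate of $\tau_d$ is constant and each of the other two is injective. In particular lines of different types meet in at most one point. Since $y+e_i=d-e_j-e_l$, an $i$-plane has $k_jk_l$ points of equal mass, and it is a grid of $j$-lines and $l$-lines.

By Lemma~\ref{lem:branch}(2), the partitions into $i$-lines and into $i$-planes are independent. So every $i$-line meets every $i$-plane, the measure on $\Omega$ is uniform, and each such intersection has
\[
t=k_1k_2k_3/|\Omega|
\]
points. There are $k_i/t$ planes of type $i$. An $i$-line lies in a single $j$-plane and a single $l$-plane, so the three partitions into planes are mutually independent.

It follows that three planes of different types intersect in $t^2$ points, and that a line meeting this intersection meets it in $t$ points. The intersection thus has $t$ lines of each type, and two of different types meet in it exactly once. Its $i$-lines carry distinct $i$th symbols, because they all meet a common $j$-line. We have found a subsquare of order $t$. By (G2), either $t=q$ or $t\le3$.

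If $t=q$, then $d$ is full and there is just one plane of each type. It therefore suffices to show that when $t\le3$, no $k_i$ equals $q$ and at most one exceeds $4$.

Suppose that $t\le3$. Choose $\min(k_i/t,7)$ planes of each type $i$. Let $\nu$ be the measure conditioned on the points that lie in a chosen plane of every type. There are at most $9\cdot7^3$ such points, and an $i$-line containing one contains at least $\min(k_i,7)$. Lemma~\ref{lem:hall} with $D=\{d\}$ gives
\[
\sum_i\frac1{\min(k_i,7)}\ge1.
\]
As $\frac12+\frac15+\frac15<1$, at most one $k_i$ exceeds $4$.

Suppose that $k_1=q$. As $\frac17+\frac12+\frac13<1$, we have $k_2=k_3=2$. Each $1$-plane then carries a rectangle of type $1$. There are at most four $1$-lines, so these rectangles have their entries in one set of four symbols. The $q$ distinct triples on a given $1$-line are covered by these rectangles, and each rectangle contains at most two of them. This contradicts (G3). The other types are the same.
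\end{proof}

\begin{lemma}\label{lem:propagate}
Almost surely, if $d$ and $d^*=d-e_2+e_3$ are both full, then $k_1(d_1+1)\ge2$.
\end{lemma}

\begin{proof}
Work on the event in $\cI$ where both triangles are full and $k_1(d_1+1)=1$. Let $u=d-e_2=d^*-e_3$ be their common site. By Lemma~\ref{lem:branch}(3), $x(u+e_1-e_3)$ is measurable for $\cC(u-e_3)=\cC(d-\one+e_1)$. By Proposition~\ref{prop:triangle}(2), it is $\cF_1(d_1-1)$-measurable. Using $d^*$, the same holds for $x(u+e_1-e_2)$. These two colors determine $x(u)$ through the triangle $u+e_1$. Since $u_1=d_1$ and $k_1(d_1)=q$, the event is null.
\end{proof}

\section{Invariant measures and joinings}

\subsection{Invariant measures}
In this subsection $x$ is the only process, so $\cF_i=\cA_i$.

\begin{prop}\label{prop:main}
If an invariant measure $\mu$ on $X_L$ has $k_1(a)\ge2$ almost surely for all $a$, then $\mu=\lambda$.
\end{prop}

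\begin{proof}
Each sequence $(k_i(a))_{a\in\Z}$ is stationary, so almost surely all its finite patterns have densities. Conditioning $\mu$ on a $\Z^2$-invariant set does not change the branching numbers, and under the conditioned measure $\E\log k_i(a)$ is the entropy for each $i$. By the ergodic theorem, the three sequences $\log k_i(a)$ therefore have the same mean $\bar h$ at almost every point. We have $\bar h\ge\log2$, and we must show that $\bar h=\log q$ almost everywhere.

Suppose first that some triangle is full, so that $k_2(b)=q$ for some $b$. Apply Proposition~\ref{prop:triangle}(1) to the triangles $(1-b-c,b,c)$. For each $c$, either $k_1(1-b-c)=k_3(c)=q$, or else $k_3(c)=1$ while $k_1(1-b-c)\ge2$. The means are equal, so the second case has density zero. Thus $\bar h=\log q$.

It remains to show that the set of points with no full triangle is null. We find at such points finite patterns of branching numbers for which the conditional measures violate Lemma~\ref{lem:hall}. Each such pattern has probability zero, and there are countably many.

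\emph{Step 1: one of the sequences is bounded.} Any levels $b,c$ of types $2,3$ belong to a triangle. By Proposition~\ref{prop:triangle}(1), $k_2(b)$ and $k_3(c)$ cannot both exceed $4$. By symmetry we may assume that $k_3(c)\le4$ for all $c$. Then $\log2\le\bar h\le\log4$. Consequently $\{c\colon k_3(c)\ge2\}$ has density at least $1/2$, and $\{a\colon k_1(a)>2^{10}\}$ has density at most $1/5$.

\emph{Step 2: $k_2(b)\le6$ for all $b$.} Suppose that $k_2(b)\ge7$. Since $1/2>2/5$, there are $a,c$ with
\[
a+b+c=0,\qquad k_3(c)\ge2,\qquad k_1(a),k_1(a+1)\le2^{10}.
\]
Put $u=(a,b,c)$, $d=u+e_3$, $d'=u+e_1$ and $y=u-\one$, and condition on $\cC(y)$. Let $G$ be a union of seven atoms of $\cC(y+e_2)$, or of all of them if there are fewer. By Lemma~\ref{lem:branch}(4), $G$ has mass at least $7/k_2(b)$. Let $\nu$ be the measure conditioned further on $G$. By the same lemma applied at $y+e_2$, the triples $\tau_d,\tau_{d'}$ take at most $14\cdot2^{24}$ values under $\nu$.

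For $i=1,3$, the set $G$ belongs to $\cC(d-e_i)$, so~\eqref{eq:spread} still holds with $m_i(d)=k_i(d_i)$. By Lemma~\ref{lem:branch}(2), $G$ is independent of $\cC(d-e_2)$, so~\eqref{eq:spread} holds with $m_2(d)=7$. The same applies to $d'$. Lemma~\ref{lem:hall} now gives
\[
\theta_1(d),\theta_3(d')\le\tfrac12,\qquad\theta_2(d),\theta_2(d')\le\tfrac17.
\]
Hence $\theta_3(d),\theta_1(d')\ge\frac5{14}$. But~\eqref{eq:capacity} at $u$ requires $\theta_3(d)+2\theta_1(d')\le1$, a contradiction.

\emph{Step 3: counting in a large region.} The set $\{b\colon k_2(b)\ge2\}$ now has density at least $\log2/\log6>1/3$. Choose $y_2$ such that at least $14$ of the levels $y_2+1,\dots,y_2+40$ have $k_2\ge2$. The integers $y_3$ with the same property for $k_3$ have density at least $7/27$, because the mean number of such levels is at least $20$. The integers $y_1$ with
\[
k_1(y_1+1)\cdots k_1(y_1+80)>4^{400}
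\]
have density at most $1/5$. So we can choose $y$ with $|y|=-80$ such that $y_3$ has the first property and $y_1$ does not have the second.

Let $D$ be the set of triangles $d\ge y+\one$, and condition on $\cC(y)$. There are $\binom{80}2$ triangles in $D$, and they involve at most $\binom{82}2=\binom{80}2+161$ sites. By Lemma~\ref{lem:branch}(4), at most $\binom{80}2\,4^{400}6^{80}4^{80}<e_0$ triples occur. Summing~\eqref{eq:capacity} over the sites gives
\[
\sum_{d\in D}\min_ik_i(d_i)\le\binom{80}2+161.
\]
However, at least $14^2=196$ triangles of $D$ have all three branching numbers at least $2$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measures}]
If $T_i$ is ergodic, then $k_i(a)$ is the constant $e^{h(\mu)}$. So (1) follows from Proposition~\ref{prop:main} and the symmetry between types.

For (2), note that $\log4<\frac1{20}\log q$. Hence in each type, the levels with branching number at least $5$ have density greater than $3/4$. For every $a$ we can therefore find a triangle $d=(a,b,c)$ with
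\[
k_2(b),\ k_2(b-1),\ k_3(c),\ k_3(c+1)\ge5.
\]
If $k_1(a)\ge2$, then $d$ and $d-e_2+e_3$ are full by Proposition~\ref{prop:triangle}(1). So $k_1(a+1)\ge2$ by Lemma~\ref{lem:propagate}. The events $\{k_1(a)\ge2\}$ are thus nested, and they have the same positive measure. They are therefore equal and $\Z^2$-invariant. By ergodicity Proposition~\ref{prop:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:randomize}(2)]
As in the proof of part (1), the hypothesis passes to every limit point $\nu$ of the averages of $F_L^n\mu$. It forces $k_1\ge2$, so $\nu=\lambda$ by Proposition~\ref{prop:main}. We conclude as before.
\end{proof}

\begin{cor}\label{cor:subshifts}
Let $Y\subsetneq Q^\Z$ be a nonempty subshift with $F_L(Y)\subset Y$. Then $Y$ has entropy at most $\frac45\log q$. If $Y$ has a unique measure of maximal entropy, then its entropy is zero.
\end{cor}

\begin{proof}
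The map $F_L$ is $q$-to-one, so it preserves entropy. It therefore has a fixed point in the compact convex set of measures of maximal entropy on $Y$. Apply Theorem~\ref{thm:measures}(2) to the ergodic components of the corresponding measure on $X_L$. A unique measure of maximal entropy is ergodic for the shift, and then Theorem~\ref{thm:measures}(1) applies.
\end{proof}

\subsection{Joinings}

\begin{lemma}\label{lem:dichotomy}
Suppose that $x$ has law $\lambda$. In any frame, almost surely $k_i(a)\in\{1,q\}$, and $k_i(a)=q$ implies $k_i(a+1)=q$.
\end{lemma}

\begin{proof}
Take $i=1$. We can lower the frame levels of types $2$ and $3$ without changing $k_1$. By Lemma~\ref{lem:remote}, this makes any finitely many of the numbers $k_2(b)$ and $k_3(c)$ equal to $q$, with probability as close to $1$ as we wish. Now apply Proposition~\ref{prop:triangle}(1) and Lemma~\ref{lem:propagate}.
\end{proof}

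\begin{proof}[Proof of Theorem~\ref{thm:joinings}]
It suffices to show that if the coordinates are not independent, then two of them are copies. Indeed, we can then delete one of the two and use induction. Pass to a minimal dependent family $x^1,\dots,x^r$, with alphabet sizes $q_s$. Its law is not uniform, so its entropy is less than $\sum\log q_s$. By~\eqref{eq:chain}, the entropy of $x^1$ relative to the others is less than $\log q_1$. By Lemmas~\ref{lem:ray} and~\ref{lem:dichotomy},
\begin{equation}\label{eq:determined}
\text{for each $i$, some frame for $x^1$ has $k_i(0)=1$ with positive probability.}
\end{equation}

\emph{Step 1: $r=2$.} Suppose that $r\ge3$. Start from~\eqref{eq:determined} with $i=1$ and lower the level of $x^2$. Since $x^1$ is independent of $(x^3,\dots,x^r)$, Lemma~\ref{lem:remote} shows that the branching number eventually becomes $q_1$. So there are a level $b$, an algebra
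\[
\cF=\cA_1^{x^1}(-1)\vee\cA_1^{x^2}(b-1)\vee\bigvee_{s\ge3}\cA_1^{x^s}(a_s),
\]
and an event $B\in\cI$ of positive measure on which $x^1(0)$ is uniform given $\cF$ but is determined by $\cF\vee\cA_1^{x^2}(b)$.

Now choose a frame for $x^2$ with $\cF_1(b-1)=\cF$, and a triangle $d$ with $d_1=b$. On $B$ we have $k_1(b)\ne1$, so $k_1(b)=q_2$. In types $2$ and $3$, give $x^1$ the level $0$ and give $x^3,\dots,x^r$ very low levels. By minimality $x^2$ is independent of $x^1$, so Lemma~\ref{lem:remote} makes $d$ full on a subset of $B$ of positive measure. There, $x^1(0)$ is measurable for $\cC(d-\one+e_1)$. By Proposition~\ref{prop:triangle}(2) it is $\cF$-measurable, a contradiction.

\emph{Step 2: matching the rows.} Write the two processes as $x\in X_L$ and $x'\in X_{L'}$, with alphabet sizes $q,q'$, and fix a type $i$. Let $k(a;a')$ be the branching number of row $a$ of $x$ when $x'$ has level $a'$, and define $k'(a';a)$ symmetrically. Computing the conditional probability of the pair of rows in two orders gives
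\[
k(a;a'-1)\,k'(a';a)=k'(a';a-1)\,k(a;a').
\]
Say that $a$ is \emph{matched} to $a'$ if $k(a;a'-1)=q$ and $k(a;a')=1$. By the identity, this forces $q=q'$ and is symmetric in $x$ and $x'$. By monotonicity, a level is matched to at most one level. By Lemma~\ref{lem:remote}, $k(a;a')=1$ exactly when $a$ is matched to a level $m(a)\le a'$.

Lemma~\ref{lem:dichotomy} shows that if $a+1$ is matched, then so is $a$, and $m(a)\le m(a+1)$. The events that $a$ is matched are thus nested and of equal measure, so they are invariant. By~\eqref{eq:determined} and ergodicity, every level of $x$ is matched. The same holds for $x'$. So $m$ is an increasing bijection of $\Z$, that is, $m(a)=a+n_i$. The integer $n_i$ is invariant, hence constant. Exchanging $x$ and $x'$ if necessary, assume that $n=(n_1,n_2,n_3)$ has $|n|\ge0$.

\emph{Step 3: matching the symbols.} Fix a triangle $d$ and put $d'=d+n$. Let
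\[
\cF_i^-=\cA_i^x(d_i-1)\vee\cA_i^{x'}(d_i'-1).
\]
By Step 2, adjoining row $d_i$ of $x$ or row $d_i'$ of $x'$ gives the same algebra $\cF_i^+$, with $q$ atoms over $\cF_i^-$. Put $\cC^\pm=\bigcap_i\cF_i^\pm$. We can view these algebras in a frame for $x$ or in a frame for $x'$.

In the first view $d$ is full. By Proposition~\ref{prop:triangle}(2) and Lemma~\ref{lem:branch}(3), $\cC^+$ has $q^2$ atoms over $\cC^-$. If $|d'|\ge2$, three applications of Lemma~\ref{lem:branch}(3) in the second view would give $q^3$ atoms. So $|n|=0$, and $d'$ is a full triangle for $x'$.

Given $\cC^-$, the atoms of $\cC^+$ therefore correspond bijectively both to $L$ and to $L'$. The $i$-lines are the same in the two views. They are labeled bijectively by $x(d-e_i)$, and also by $x'(d'-e_i)$. This gives an isotopy $(g_1,g_2,g_3)$ from $L$ to $L'$ with $x'(d'-e_i)=g_i(x(d-e_i))$. By (G4) there is only one isotopy, so it is not random and does not depend on $d$. Every site has the form $d-e_i$ for each $i$. Hence $g_1=g_2=g_3$, and $x'$ is a copy of $x$.
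\end{proof}

The following consequences are standard in the theory of minimal self-joinings~\cite{dJR}.

\begin{cor}\label{cor:mixing}
For generic $L$, the system $(X_L,\lambda)$ is mixing of all orders and has no nontrivial proper factors. Its only measurable automorphisms are the translations.
\end{cor}

\begin{proof}
A large translation $v$ has some large positive coordinate $v_i$. Then a side of $\Delta(z+v)$ of type $j\ne i$ is independent of $\cA_i(z_i)$, by Lemma~\ref{lem:ray}. So $\lambda$ is mixing. A limit of joint laws of translates that move apart is thus a pairwise independent joining. Its ergodic components are also pairwise independent, because $\lambda\times\lambda$ is ergodic. By Theorem~\ref{thm:joinings} they are product measures, which gives mixing of all orders.

Given a factor, apply the theorem and (G4) to the ergodic components of the relatively independent self-joining. On functions of mean zero, the projection onto the factor is then a combination $\sum c_vT^v$ of translations, with $c_v\ge0$ and $\sum c_v\le1$. If it fixes a nonzero function, then strict convexity and mixing force $c_0=1$. For the last claim, apply the theorem to the graph of an automorphism.
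\end{proof}

\section{Random Latin squares}

In this section $L$ is chosen uniformly among the Latin squares on $Q$. We view it as an array $L(r,c)$, and the word ``row'' refers to this array.

The next estimate uses switchings of the kind found in~\cite{Pit,CGW}. Related estimates appear in~\cite{AW}, and we recall a sharper general bound announced by Allsop and Morris. We claim no novelty for the lemma, but include a proof.

\begin{lemma}\label{lem:switch}
For each $e$ there is $C_e$ such that any set $P$ of $e$ triples is contained in $L$ with probability at most $C_eq^{-e}$.
\end{lemma}

\begin{proof}
We may assume that $q$ is large and that $P$ lies in some Latin square. If $P$ occupies $e$ columns, symmetry under permutations of the columns bounds the probability by $1/(q(q-1)\cdots(q-e+1))$. We use downward induction on the number of occupied columns.

Suppose that column $c$ has entries of $P$ in a set $I$ of at least two rows. Fix an unoccupied column $c'$. For $\emptyset\ne J\subsetneq I$, form $P_J$ by moving the entries in the cells $J\times\{c\}$ to column $c'$. Let $\Omega$ be the set of squares containing $P$, and $\Omega'$ the set of squares containing some $P_J$. It suffices to show that $|\Omega|=O_e(|\Omega'|)$.

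Call a row \emph{free} if $P$ has no entry in it. Define a permutation $\rho$ of the rows by $L(\rho r,c)=L(r,c')$. Exchanging the entries of columns $c,c'$ along a cycle of $\rho$ gives another Latin square; we call this \emph{switching} the cycle. Fix $i_0\in I$. We divide $\Omega$ into four classes, putting each square in the first class that applies.

\emph{Class $0$: $\rho i$ is not free for some $i\in I$.} For given $L$, $i$ and $r$, only one column $c'$ has $L(i,c')=L(r,c)$. By symmetry among the unoccupied columns, $|\Omega_0|\le e^2|\Omega|/(q-e)$.

\emph{Class $1$: $I$ is not contained in one cycle of $\rho$.} Switching the cycle through $i_0$ is an injection into $\Omega'$. So $|\Omega_1|\le|\Omega'|$.

\emph{Class $2$: $I$ lies in a cycle $Z$ of length at most $q/10$.} Let $r=\rho i_0$ and choose a free row $r'\notin Z$, in at least $4q/5$ ways. Define a permutation $\kappa$ of the columns by $L(r,\kappa\gamma)=L(r',\gamma)$. If $c$ and $c'$ lie in the same cycle of $\kappa$, first switch the $\rho$-cycle through $r'$. This multiplies $\kappa$ by the transposition $(c\ c')$, and so separates $c$ from $c'$. Then exchange rows $r,r'$ along the $\kappa$-cycle through $c'$.

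The result lies in $\Omega$. Its permutation $\rho'$ satisfies $\rho'i_0=r$ and $(\rho')^{|Z|}r'=r$. We can therefore undo the operation if we know $|Z|$ and whether the first switch was made. Thus $\frac45q|\Omega_2|\le\frac15q|\Omega|$.

\emph{Class $3$: $I$ lies in a cycle $Z$ of length greater than $q/10$.} Removing $I$ cuts $Z$ into at least two arcs, each beginning with a free row. Choose a free row $r$ in a longest arc, in at least $q/(20e)$ ways. Let $r'=\rho i$, with $i\in I$, be the first row of another arc. Let $W$ consist of the rows strictly between $r$ and $r'$, going forward from $r$. Then $\emptyset\ne W\cap I\subsetneq I$.

Exchange columns $c,c'$ in the rows of $W$, and exchange the two symbols $s=L(r,c')$ and $s'=L(r',c)$ in their cells. Every column is still a permutation. Row $r$ now has $s'$ twice and lacks $s$, and row $r'$ has $s$ twice and lacks $s'$. For each column, draw an arrow from its symbol in row $r$ to its symbol in row $r'$. The arrows form cycles and two paths from $s'$ to $s$. Exchange rows $r,r'$ along one of these paths. The result is a Latin square $L'\in\Omega'$.

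To undo this, guess $i$. The symbol $s'=L'(i,c)$ occurs in column $c'$ in row $r$ or row $r'$, which leaves at most $2q$ choices for $(r,r')$. The symbol $s$ is one of the two entries of these rows in column $c$. The reversed path is the unique path from $s$ to $s'$. Once it is restored, $W$ is recovered by following columns $c',c$ from $s$ to $s'$. Hence $\frac q{20e}|\Omega_3|\le4eq|\Omega'|$.

Altogether $|\Omega|\le(\frac14+o(1))|\Omega|+(1+80e^2)|\Omega'|$, as required.
\end{proof}

\begin{thm}\label{thm:random}
The probability that $L$ is generic tends to $1$ as $q\to\infty$.
\end{thm}

\begin{proof}
Allsop and Wanless~\cite{AW} proved that with probability tending to $1$ there is no proper subsquare of order $4$ or more, which is (G2). McKay and Wanless~\cite{MW} proved that with probability tending to $1$ there is no nontrivial isotopy from $L$ to itself, which is (G4).

For each $e\le e_0$, there are $O(q^{e-1})$ sets of $e$ triples involving fewer than $e$ symbols. By Lemma~\ref{lem:switch}, (G1) fails with probability $O(1/q)$.

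For (G3), the triples with $i$th coordinate in $Y$ form a $4$-regular bipartite graph on the other two coordinates. The rectangles in question are its $4$-cycles, and each meets boundedly many others. If there are at least $q/2$ of them, then there are at least $\delta q^5$ families of five disjoint ones, with $\delta>0$ absolute. Such a family consists of $20$ triples involving at most $24$ symbols. By Lemma~\ref{lem:switch}, the expected number of families, over all $Y$, is $O(q^4)$. By Markov's inequality, (G3) fails with probability $O(1/q)$.
\end{proof}

\section{Further directions}\label{sec:further}

Our argument finds contradictions in regions of bounded size. It cannot detect a measure whose branching levels are very sparse in all three directions, and such measures do exist on Ledrappier's system.

\begin{question}
For almost every Latin square, is $\lambda$ the only $\Z^2$-ergodic measure of positive entropy? Is it the only nonatomic invariant measure?
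\end{question}

A positive answer to the first part would show that all proper subsystems have entropy zero. The second part is the exact analog of Furstenberg's problem.

Conditions (G1)--(G4) are finite, but far too large to test on examples.

\begin{question}
What is the smallest order of a Latin square satisfying the conclusion of Corollary~\ref{cor:mixing}? If a Latin shift is not mixing of all orders, must it involve an abelian group?
\end{question}

Finally, we used the triangle to equate the entropies in the three directions.

\begin{question}
Do the theorems extend to rules on an arbitrary convex polygon that are bijective at each vertex, at least when no two sides are parallel?
\end{question}

\end{document}
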